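\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathfrak{g}}
\newcommand{\CC}{\mathfrak{c}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\NN}{\mathfrak{n}}
\newcommand{\AAA}{\mathfrak{a}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\ppp}{\mathcal{P}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\yy}{\langle\!\langle y\rangle\!\rangle}

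\title{A Kuranishi theorem for abelian and dg categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that the deformation theory of a smooth and proper
non-commutative space \emph{converges}. Every smooth and proper complex dg
algebra has a convergent minimal model, and this model has a convergent
versal deformation over an analytic germ. The family induces all other
convergent deformations and it stays versal at nearby points. In particular,
if an abelian category has a smooth and proper derived category, then its flat
deformations are governed by an analytic germ.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we pass from infinitesimal to analytic deformations of
non-commutative spaces. Lowen and Van den Bergh \cite{LV1} extended
Gerstenhaber's theory \cite{Ge} from algebras to abelian categories, with a
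view to non-commutative algebraic geometry. Their deformations are controlled
by a Hochschild complex \cite{LV2}, and the same complex controls the
\emph{curved} deformations of the derived category. Much is known by now about
such deformations over Artin rings and over $\C[[t]]$
\cite{BKP,KL,LV3,Lu}.

To obtain new spaces, and moduli of them, one has to give the parameters
actual values. One cannot expect to do this algebraically, since already the
general deformation of a K3 surface is not algebraic. For complex manifolds
the answer is Kuranishi's theorem \cite{Ku}, which was extended to compact
complex spaces by Grauert \cite{Gr}. These theorems rest on elliptic operators
and on Stein coverings respectively. An abstract category offers neither. We
show that the theorem holds nevertheless.

In the rest of this introduction $A$ is a smooth and proper dg algebra over
$\C$, graded by $\Z$ or by $\Z/2$. Such algebras describe the derived
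categories of smooth proper varieties and all their admissible subcategories,
as well as the matrix factorizations of an isolated singularity. An
$A_\infty$-structure $(m_n)_n$ on the finite dimensional space $H^*(A)$ is
called \emph{convergent} if the norms of the $m_n$ grow at most exponentially.
We prove the following results (see \S\ref{statement}).
\begin{enumerate}
\item $A$ has a convergent minimal model $m$.
\item There are a holomorphic map germ $\kappa:\HH^2(A)\lra\HH^3(A)$ and a
convergent family $m(t)$ of curved $A_\infty$-structures over the analytic
germ $S=\kappa^{-1}(0)$, with $m(0)=m$, whose completion is a hull for the
curved deformations of $A$. In fact the whole $L_\infty$-structure on
$\HH^*(A)[1]$ may be chosen convergent.
\item Every convergent deformation of $m$, over any analytic germ, is
convergently isomorphic to a pullback of this family.
\item The fibre at a point $t\in S$ near $0$ has finite dimensional analytic
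Hochschild cohomology, and the family is formally versal at $t$.
\end{enumerate}
In \S\ref{abelian} we apply this to an abelian category $\aaa$ whose bounded
derived category is smooth and proper.
\begin{enumerate}
\setcounter{enumi}{4}
\item The flat deformations of $\aaa$ have a hull which is the completion of
an analytic local ring.
\item Every formal deformation of $\aaa$ agrees, to any prescribed order, with
a convergent family of curved $A_\infty$-algebras over a disc.
\end{enumerate}
For example, by (6) every projective Poisson manifold, a K3 surface included,
has a quantization which is defined for small \emph{complex values} of $\hbar$.

Let us compare this with earlier work. For $\aaa=\operatorname{coh}(X)$ with
$X$ smooth and projective, (5) follows from formality \cite{Ko1,Ko2} and
harmonic theory. This argument yields no convergent family, since the formality
morphism is not known to converge. Deformations along which the powers of an
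ample line bundle lift can be described by coordinate rings \cite{DL,Ko1}, and
for complex tori there are explicit non-formal deformations (see \cite{AB}).
Convergent minimal models for $\operatorname{Ext}$-algebras of coherent sheaves
are obtained from harmonic theory, and they are used to deform objects inside a
fixed category \cite{vG,Tod}. For general smooth and proper algebras,
Kontsevich and Soibelman observed that finitely many of the $m_n$ determine $A$
\cite{KS}, and To\"en proved that $A$ is defined over a finitely generated ring
\cite{Toe}. We know of no earlier convergence theorem in this generality.

As in \cite{KS}, we view an $A_\infty$-structure as a vector field in
non-commuting variables. The difficulty is that the Gerstenhaber bracket loses
a derivative, so that the usual recursive solution of the Maurer-Cartan
equation gives no exponential bound. Our main observation, in \S\ref{local},
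is that smoothness provides a homotopy for the Hochschild complex which only
touches the two ends of a word. The commutator of such an operator with a
vector field loses no derivative. Hence a single homotopy serves for all
nearby structures, curved or not, and this takes the place of ellipticity. In
\S\ref{newton} we feed it into a Newton iteration. The iteration itself is of
a classical type \cite{Ha,Mo}.

The fibres of our families are curved $A_\infty$-algebras, and we do not
attach an abelian category to each of them (see Remark \ref{fibres}). Also,
(6) does not settle Kontsevich's question \cite{Ko1} whether his particular
quantization converges.

\section{Preliminaries}

\subsection{Conventions}
We work over $\C$. Gradings are by $\Z$ or by $\Z/2$, and in the second case
upper indices are read modulo $2$. Products of graded spaces are formed
degreewise. Commutators and tensor products of maps obey the Koszul sign rule.

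We fix a dg algebra $A$ which is \emph{proper}, i.e.\ $\dim H^*(A)<\infty$, and
\emph{smooth}, i.e.\ perfect over $A\otimes A^{\mathrm{op}}$. Then $\HH^*(A)$
is finite dimensional.

\subsection{$A_\infty$-structures as derivations}
Put $W=H^*(A)[1]$, $TW=\bigoplus_{n\ge0}W^{\otimes n}$ and
\[
C=\Hom(TW,W)=\prod_{n\ge0}\Hom(W^{\otimes n},W).
\]
For a linear map $\varphi$ defined on $TW$ we write
$\hat\varphi=\sum_{i,j}1^{\otimes i}\otimes\varphi\otimes1^{\otimes j}$. Thus
$\hat\varphi$ applies $\varphi$ to a segment of a word, in all possible ways.
The Gerstenhaber bracket on $C$ is
$[\varphi,\psi]=\varphi\hat\psi-(-1)^{|\varphi||\psi|}\psi\hat\varphi$.

A \emph{curved $A_\infty$-structure} is an element $m=(m_n)_{n\geq0}\in C^1$
with $m\hat m=0$. It is a \emph{minimal model} of $A$ if $m_0=m_1=0$ and the
resulting $A_\infty$-algebra is quasi-isomorphic to $A$. Minimal models exist
(see \cite{LH}). Given one, $(C,[m,-])$ is a dg Lie algebra with cohomology
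\[
V=\HH^*(A)[1].
\]
For an Artin local $\C$-algebra $R$, we denote by $\Def_A(R)$ the set of
Maurer-Cartan elements of $C\otimes\MM_R$ modulo gauge equivalence. These are
the isomorphism classes of curved $R$-deformations of $m$.

Let $y=(y_j)_j$ be a homogeneous basis of $W^*$. The dual of the coalgebra $TW$
is the algebra $\C\yy$ of non-commutative power series. Sending $\varphi$ to
minus the transpose of $\hat\varphi$, we identify $C$ with the Lie algebra of
continuous derivations $\sum_jf_j\,\partial/\partial y_j$ of $\C\yy$.
Isomorphisms of $A_\infty$-structures become changes of variables.

\subsection{Convergent deformations}
A power series in finitely many variables, commuting or not, is
\emph{convergent} if for some constant $K$ the coefficient of every monomial of
length $n$ has absolute value at most $K^{n+1}$. A derivation or a change of
variables is convergent if its values on the variables are.

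\begin{definition}
Let $m$ be a convergent minimal model. Let $T$ be an analytic germ, with local
ring $\C\{s_1,\dots,s_e\}/I$.
\begin{enumerate}
\item A \emph{convergent deformation} of $m$ over $T$ is a convergent
derivation $m_T=\sum_jf_j(s,y)\,\partial/\partial y_j$ of degree one, equal to
$m$ at $s=0$, such that the coefficient in $[m_T,m_T]$ of every word in $y$
lies in $I$.
\item A \emph{convergent isomorphism} between two such deformations is a
convergent change of variables $y_j\mapsto g_j(s,y)$ of degree zero which is
the identity at $s=0$ and which intertwines them modulo $I$.
\end{enumerate}
\end{definition}

\subsection{Universal elements}\label{universal}
It is convenient to encode the base and the family in a single derivation.
Choose a homogeneous basis $(v_a)_a$ of $V$ and graded commuting variables
$x_a$ of degree $1-|v_a|$. Put $\ooo=\C[[x]]$, with maximal ideal $\MM$, and
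put $\ppp=\ooo\yy$. Let $\GG$ be the Lie algebra of continuous derivations of
$\ppp$ which preserve $\ooo$. Then
\[
\GG=\ooo\,\hat\otimes\,\CC,\qquad\text{where}\quad
\CC=\Bigl(\bigoplus_a\C\,\partial/\partial x_a\Bigr)\oplus C.
\]
For $D\in\GG^1$ we put $\Omega(D)=\frac12[D,D]$. We write $D=Q+m(x)$, where $Q$
is a derivation of $\ooo$ and $m(x)\in\ooo\,\hat\otimes\,C$.

Suppose that $\Omega(D)=0$ and that $Q(x_a)\in\MM^2$ for all $a$. Then $\ad D$
preserves $\MM\GG$. It induces a differential $d$ on $\GG/\MM\GG=\CC$, given by
\begin{equation}\label{cone}
d\varphi=[m(0),\varphi]\quad(\varphi\in C),\qquad
d(\partial/\partial x_a)=\pm\frac{\partial m}{\partial x_a}(0).
\end{equation}

\begin{definition}
Such a $D$ is a \emph{universal element} for the minimal model $m$ if $m(0)=m$
and $(\CC,d)$ is acyclic.
\end{definition}

Acyclicity means that the cocycles $(\partial m/\partial x_a)(0)$ give a basis
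of $H^*(C)$. So a universal element is the same as a minimal
$L_\infty$-structure $Q$ on $V$, together with an $L_\infty$-quasi-isomorphism
$m(x)-m$ from $V$ to $C$.

Set all $x_a$ of non-zero degree equal to zero, and denote the remaining
variables by $t$. They are coordinates on $V^1=\HH^2(A)$. Then $Q$ becomes a
formal map $\kappa:\HH^2(A)\lra\HH^3(A)$, and $m(t)$ is a curved
$A_\infty$-structure modulo the components of $\kappa$. The following is the
minimal model theorem for dg Lie algebras, combined with the homotopy
invariance of their deformation functors.

\begin{proposition}[{\cite[\S4]{Ko2}, \cite{Ma}}]\label{formal}
Every minimal model has a universal element. For any universal element, the
ring $\C[[t]]/(\kappa)$ with the family $m(t)$ is a hull for $\Def_A$.
\hfill\qed
\end{proposition}

\subsection{Weights}
We give each $y_j$ weight $1$ and each $x_a$ weight $w$. The integer $w\geq1$
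will be chosen in \S\ref{choice}. If $f$ is a monomial, then
$f\,\partial/\partial x_a$ and $f\,\partial/\partial y_j$ have by definition
the weight of $f$. On $\CC$ the weights do not depend on $w$, and on $C$ the
weight is the arity.

We write $\GG_n$ for the finite dimensional part of weight $n$, and $F^n$ for
the elements having no components of weight less than $n$. An operator
\emph{raises weights} if it maps $F^n$ into $F^{n+1}$ for every $n$. For a
finite sum $a$ of monomials, $\|a\|$ denotes the sum of the absolute values of
the coefficients.

\section{Local homotopies}\label{local}

In this section we construct a contraction of $(\CC,d)$, up to terms which
raise weights, whose commutators with derivations are bounded. This is where
smoothness enters.

\subsection{Local operators}
Every $f\in\C\yy$ can be written uniquely as
\begin{equation}\label{deletion}
f=f(0)+\sum_jy_j\,\tau_j(f).
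\end{equation}
So $\tau_j$ deletes an initial letter $y_j$ and kills all other words. Let $E$
be the span of the symbols $\partial/\partial x_a$ and $\partial/\partial y_j$,
so that $\CC\subset\C\yy\otimes E$.

\begin{definition}
An operator on $\C\yy\otimes E$ is \emph{local} if it lies in the algebra
generated by $\End(E)$, the $\tau_j$, and the left and right multiplications by
the $y_j$. A local operator on $\CC$ is the restriction of one which preserves
$\CC$. An operator is \emph{formally local} if it is a sum $\sum_{n\ge n_0}h_n$,
where $h_n$ is local and changes weights by exactly $n$.
\end{definition}

The formally local operators form an algebra. By \eqref{deletion} the
projection $f\mapsto f(0)$ is local. Hence so is every operator which sends one
monomial to another and kills the remaining ones. It follows that every
operator on $\CC$ which vanishes on some $F^n$ is formally local.

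We extend local operators $\ooo$-linearly from $\CC$ to $\GG$.

\begin{lemma}\label{bounds}
Let $h$ be local. There is an integer $c\geq w$ such that the following hold
for all $a\in\GG_i$ and $b\in\GG_j$.
\begin{enumerate}
\item $[a,b]\in F^{i+j-c}$ and $\|[a,b]\|\le(i+j)\|a\|\|b\|$. The same holds
with $a(f)$ in place of $[a,b]$, for $f\in\ppp$ of weight $j$.
\item $hb\in F^{j-c}$ and $\|hb\|\le c\|b\|$.
\item $\|[\ad a,h]b\|\le c(1+i)\|a\|\|b\|$.
\end{enumerate}
\end{lemma}

The point of (3) is that the bound does not involve $j$.

\begin{proof}
A monomial derivation of weight $i$ sends a monomial of weight $j$ to a signed
sum of at most $j$ monomials, of weight $i+j-1$ or $i+j-w$. This gives (1).
Statement (2) is clear for the generators, and it passes to sums and products.

For (3), let $L_a$ be the action of $a$ on the first factor of
$\ppp\otimes E$. Then $[a,b]=L_ab\mp L_ba$. The operator $b\mapsto L_ba$ has
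norm at most $i\|a\|$, so its commutator with $h$ obeys the required bound. It
remains to bound the norm of $[L_a,h]$ by a constant times $\|a\|$. By the
Leibniz rule it is enough to do so for the generators. Elements of $\End(E)$
commute with $L_a$. The commutator of $L_a$ with left or right multiplication
by $y_j$ is the corresponding multiplication by $a(y_j)$. Finally, apply $a$
and then $\tau_l$ to \eqref{deletion}. Since $a$ preserves $\ooo$, we obtain
\[
[\tau_l,L_a]f=\sum_j\tau_l\bigl(a(y_j)\,\tau_j(f)\bigr),
\]
and this has norm at most $\|a\|\|f\|$.
\end{proof}

\subsection{The homotopy given by smoothness}

\begin{proposition}\label{smooth}
Let $m$ be a minimal model of $A$ and put $d=[m,-]$. There are an integer $N$
and a formally local operator $h_0$ of degree $-1$ on $C$ such that
\[
1-[d,h_0]=P+K,
\]
where $P$ raises weights and $K$ vanishes on $F^{N+1}$.
\end{proposition}

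\begin{proof}
Put $M=W\otimes TW\otimes W$. We regard $TW\otimes M\otimes TW$ as the space of
words in which two letters, the outer letters of $M$, are marked. When an
operation is applied to a segment containing exactly one mark, we pass this
mark on to the output. Let $b$ be the sum of those terms of $\hat m$ whose
segment does not contain both marks. Let $\mu$ be the map which applies $m$ to
the whole marked word.

Then $b$ defines an $A_\infty$-bimodule structure on $M$. Up to shifts, $M$ is
the bar resolution of the diagonal bimodule and $\mu$ is the standard
quasi-isomorphism to the diagonal (see \cite{KS,LH}). Now $M$ is the increasing
union of the sub-bimodules $M_N$ of words with at most $N$ letters between the
marks. Since the diagonal is perfect, Hochschild cohomology commutes with this
union. So for some $N$ there is a Hochschild cocycle $\sigma:TW\lra M_N$, of
even degree, such that $\mu\hat\sigma$ represents the unit of $\HH^*(A)$ up to
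sign. The cocycle condition reads
\begin{equation}\label{cocycle}
b\hat\sigma=\hat\sigma\hat m.
\end{equation}

For $\varphi\in C$, let $\varphi^\sharp$ be the sum of those terms of
$\hat\varphi$ whose segment contains the right mark but not the left one. We
define
\[
h_0\varphi=\mu\,\varphi^\sharp\,\hat\sigma.
\]
Thus $h_0\varphi$ is a sum of expressions
\[
m\bigl(\alpha,\ p,\ \beta,\ \varphi(\beta',q,\gamma),\ \gamma'\bigr),
\]
in which the input word is $\alpha\alpha'\gamma\gamma'$ and $p\beta\beta'q$ is
a term of $\sigma(\alpha')$, with marked letters $p$ and $q$. Fix the lengths
of $\alpha,\alpha',\beta,\beta',\gamma'$. The resulting operator deletes an
initial segment of length at most $N+1$ from the coefficient words of
$\varphi$, multiplies on both sides by words of fixed length, and applies
constant matrices. So it is local. Only finitely many choices of lengths give
any given change of weight. Hence $h_0$ is formally local.

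We now compute $[d,h_0]$. Apply $m\hat m=0$ to $\varphi^\sharp\hat\sigma$. The
terms of $\hat m$ which contain both marks produce $\widehat{h_0\varphi}$, so
that $m\,\widehat{h_0\varphi}=-\mu b\varphi^\sharp\hat\sigma$. By
\eqref{cocycle} we have $(h_0\varphi)\hat m=\mu\varphi^\sharp b\hat\sigma$.
Therefore
\[
dh_0\varphi=-\mu\,[b,\varphi^\sharp]\,\hat\sigma.
\]
In $[b,\varphi^\sharp]$ the terms in which $m$ and $\varphi$ act on disjoint
segments cancel. What remains of $\varphi^\sharp b$ is
$(\varphi\hat m)^\sharp$. What remains of $b\varphi^\sharp$ is the part of
$(m\hat\varphi)^\sharp$ in which the segment of $\varphi$ contains the right
mark. Hence
\[
[b,\varphi^\sharp]=(d\varphi)^\sharp-\varphi^{\mathrm{in}}-\varphi^{\mathrm{out}}.
\]
Here $\varphi^{\mathrm{in}}$ is the part of $(m\hat\varphi)^\sharp$ in which the
segment of $\varphi$ lies strictly between the marks, and
$\varphi^{\mathrm{out}}$ is the part in which it lies to the right of both. We
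conclude that
\[
[d,h_0]\varphi=\mu\varphi^{\mathrm{in}}\hat\sigma+\mu\varphi^{\mathrm{out}}\hat\sigma.
\]

The first term vanishes for $\varphi\in F^{N+1}$. In the second term all inputs
of $\varphi$ are letters of the input word, so this term does not lower
weights. Its weight preserving part is the one in which $\varphi$ takes the
whole input word. Let $z$ be the corresponding value of $\varphi$, and let
$\sigma_0\in M_N$ be the value of $\sigma$ on the empty word. Then this part is
the sum of those terms of $m\hat m(\sigma_0\otimes z)$ whose inner segment
contains the right mark and $z$, but not the left mark. We have $m_0=m_1=0$,
and $b\sigma_0=0$ by \eqref{cocycle}. So the relation
$m\hat m(\sigma_0\otimes z)=0$ shows that this sum equals
$-m_2(\mu\sigma_0,z)$. Hochschild coboundaries have no component of arity zero,
so $\mu\sigma_0$ is the unit of $H^*(A)$ up to sign. Hence the sum is $\pm z$,
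with a sign which does not depend on $z$. Replacing $\sigma$ by $-\sigma$ if
necessary, we are done.
\end{proof}

\subsection{Removing the error of finite rank}

\begin{proposition}\label{homotopy}
Let $d$ be the differential \eqref{cone} of a universal element. There is a
local operator $h$ of degree $-1$ on $\CC$ such that $1-[d,h]$ raises weights.
\end{proposition}

\begin{proof}
Extend $h_0$ and $P$ by zero on the $\partial/\partial x_a$, which have weight
zero. Then $G=1-[d,h_0]$ is a formally local chain map of $\CC$, and $G-P$
vanishes on $F^{N+1}$. Since $P$ preserves $F^{N+1}$, for every $k$ we have
\[
G^k=P^k+K_k,\qquad K_k(F^{N+1})=0.
\]

The complex $\CC$ is the dual of an acyclic complex, namely the sum of the
duals of its weight spaces. Transposing a contraction of the latter, we obtain
a contraction $\gamma$ of $\CC$ such that $\gamma(F^k)\subset F^{N+1}$ for all
large $k$. Fix such a $k$ and put
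\[
h'=h_0(1+G+\dots+G^{k-1})+\gamma K_k.
\]
This operator is formally local. Since $G^k$ commutes with $d$, we find
\[
[d,h']=1-G^k+K_k-\gamma[d,K_k]=1-P^k+\gamma[d,P^k].
\]
Note that $d$ preserves each $F^n$. Hence $[d,P^k]=-[d,K_k]$ vanishes on
$F^{N+1}$ and takes its values in $F^k$. So $\gamma[d,P^k]$ vanishes on
$F^{N+1}$ and takes its values in $F^{N+1}$. In particular it raises weights,
and hence so does $1-[d,h']$.

Let $h$ be the sum of the finitely many components of $h'$ which change weights
by at most zero. Then $h$ is local and $[d,h'-h]$ raises weights.
\end{proof}

\section{Solving the Maurer-Cartan equation}\label{newton}

In this section $h$ is a local operator of degree $-1$ and $c$ is as in Lemma
\ref{bounds}. For $D\in\GG^1$ we put
\[
U(D)=[\ad D,h].
\]
Roughly speaking, we show that if $U(D)$ is close to $1$, then approximate
solutions of $\Omega(D)=0$ can be corrected and nearby solutions are conjugate.

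\subsection{Estimates}
We allow coefficients in a commutative Banach algebra $R$, and we then write
$\GG_R$ and $\ppp_R$. For $a=\sum_na_n$, with $a_n$ of weight $n$, put
\[
\|a\|_\rho=\sum_n\|a_n\|\rho^n.
\]
The same symbol denotes the associated operator norm. For $R=\C$, an element is
convergent if and only if $\|a\|_\rho<\infty$ for some $\rho>0$.

Fix $0<r\le1$ and put $\Lambda=c(r/2)^{-2c}$. We have
$(1+n)(1-\delta)^n\le\delta^{-1}$ for $0<\delta<1$. So Lemma \ref{bounds}
yields the following, for $r/2\le\rho'\le(1-\delta)\rho$ and $\rho\le1$:
\begin{align}
\|[a,b]\|_{\rho'}&\le\Lambda\delta^{-1}\|a\|_\rho\|b\|_\rho,\label{E1}\\
\|a(f)\|_{\rho'}&\le\Lambda\delta^{-1}\|a\|_\rho\|f\|_\rho,\label{E2}\\
\|[\ad a,h]\|_{\rho'}&\le\Lambda\delta^{-1}\|a\|_\rho.\label{E3}
\end{align}
Moreover $\|h\|_\rho\le\Lambda$ for $r/2\le\rho\le1$.

We use the radii $r_0=r$ and $r_{k+1}=(1-\delta_k)^2r_k$, where
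$\delta_k=2^{-k-3}$. They all exceed $r/2$.

\begin{definition}
An element $D\in\GG_R^1$ is \emph{$r$-regular} if $\|D\|_r<\infty$ and
$\|1-U(D)\|_\rho\le1/4$ for all $\rho\in[r/2,r]$.
\end{definition}

\subsection{Existence}

\begin{proposition}\label{existence}
Let $D_0$ be $r$-regular and assume that
$\varepsilon_0=\|\Omega(D_0)\|_r\le2^{-8}\Lambda^{-3}$. Then there is
$D'\in\GG^1_R$ with $\Omega(D')=0$ and
$\|D'-D_0\|_{r/2}\le4\Lambda\varepsilon_0$. Moreover the following hold.
\begin{enumerate}
\item Let $\AAA\subset\GG_R$ be a graded Lie subalgebra which is closed under
coefficientwise limits and stable under $h$ and $\ad D_0$. If
$\Omega(D_0)\in\AAA$, then $D'-D_0\in\AAA$.
\item If $1-U(D_0)$ raises weights and $\Omega(D_0)\in F^n$ with $n>3c$, then
$D'-D_0\in F^{n-c}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $D_k$, write $\Omega_k=\Omega(D_k)$, $U_k=U(D_k)$ and
$\varepsilon_k=\|\Omega_k\|_{r_k}$. Assume inductively that
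$\|D_k\|_{r_k}<\infty$ and that $\|1-U_k\|_\rho\le1/2$ for $\rho\in[r/2,r_k]$.
Put
\[
\xi_k=U_k^{-1}\Omega_k,\qquad a_k=-h\xi_k,\qquad D_{k+1}=D_k+a_k.
\]
Then $\|\xi_k\|_{r_k}\le2\varepsilon_k$ and
$\|a_k\|_{r_k}\le2\Lambda\varepsilon_k$.

By the definition of $U_k$ we have $[D_k,a_k]=-\Omega_k+h[D_k,\xi_k]$.
Furthermore $[D_k,\Omega_k]=0$ and $[\ad D_k,U_k]=[\ad\Omega_k,h]$, so that
$U_k[D_k,\xi_k]=-[\ad\Omega_k,h]\xi_k$. Hence
\begin{equation}\label{step}
\Omega_{k+1}=-hU_k^{-1}[\ad\Omega_k,h]\xi_k+\tfrac12[a_k,a_k].
\end{equation}
By \eqref{E1} and \eqref{E3} this gives
\[
\varepsilon_{k+1}\le(4\Lambda^2+2\Lambda^3)\delta_k^{-1}\varepsilon_k^2
\le2^{k+6}\Lambda^3\varepsilon_k^2.
\]
So the numbers $\eta_k=2^{k+7}\Lambda^3\varepsilon_k$ satisfy $\eta_0\le1/2$
and $\eta_{k+1}\le\eta_k^2$. For $\rho\in[r/2,r_{k+1}]$, \eqref{E3} yields
\[
\|U_{k+1}-U_k\|_\rho\le2\Lambda^2\delta_k^{-1}\varepsilon_k\le\eta_k/8.
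\]
Since $\sum_k\eta_k\le1$, the inductive assumption persists. Finally
$\varepsilon_k\le2^{-k}\varepsilon_0$. So the $D_k$ converge, for the norm
$\|\cdot\|_{r/2}$, to an element $D'$ as required.

For (1), note that $U_k^{-1}$ is a Neumann series. By induction $\Omega_k$,
$\xi_k$ and $a_k$ all lie in $\AAA$.

For (2), suppose that $1-U_k$ raises weights and that $\Omega_k\in F^n$. Then
$\xi_k\in F^n$ and $a_k\in F^{n-c}$. So $U_{k+1}-U_k$ maps $F^j$ into
$F^{j+n-3c}$, and it raises weights. By \eqref{step} we have
$\Omega_{k+1}\in F^{2n-3c}\subset F^{n+1}$, and we conclude by induction.
\end{proof}

\subsection{Conjugacy}

\begin{proposition}\label{conjugacy}
Let $D_0,D_1\in\GG_R^1$ satisfy $\Omega(D_0)=\Omega(D_1)=0$.
\begin{enumerate}
\item Suppose that $D_0$ is $r$-regular, and that $\|D_1-D_0\|_r$ is smaller
than a positive constant depending only on $\Lambda$. Then there is a bounded
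$R$-algebra homomorphism $g$ of degree zero, from the series with finite norm
$\|\cdot\|_r$ to those with finite norm $\|\cdot\|_{r/2}$, such that
$gD_1=D_0g$ on the variables. It maps series in $x$ alone to series in $x$
alone. If $D_1\equiv D_0$ modulo a closed ideal of $R$, then $g\equiv1$ modulo
this ideal.
\item Suppose that $R=\C$, that $1-U(D_0)$ raises weights, and that
$D_1-D_0\in F^n$ with $n>2c$. Then there is a continuous automorphism $g$ of
$\ppp$, preserving $\ooo$, such that $g-1$ raises weights and $gD_1=D_0g$.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $U=U(D_0)$ commutes with $\ad D_0$. Starting from
$\varphi_0=D_1-D_0$, we put
\[
\psi_k=hU^{-1}\varphi_k,\qquad
D_0+\varphi_{k+1}=e^{\ad\psi_k}(D_0+\varphi_k).
\]
Then $\Omega(D_0+\varphi_k)=0$, that is,
$[D_0,\varphi_k]=-\frac12[\varphi_k,\varphi_k]$. From
$\varphi_k=[D_0,\psi_k]+hU^{-1}[D_0,\varphi_k]$ we get
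\[
\chi_k:=[\psi_k,D_0]=-\varphi_k-\tfrac12hU^{-1}[\varphi_k,\varphi_k],
\]
and hence
\begin{equation}\label{gauge}
\varphi_{k+1}=-\tfrac12hU^{-1}[\varphi_k,\varphi_k]
+\sum_{j\ge1}(\ad\psi_k)^j\Bigl(\frac{\varphi_k}{j!}+\frac{\chi_k}{(j+1)!}\Bigr).
\end{equation}
In both cases we will take $g=\lim_kg_k$, where
$g_k=e^{\psi_k}\cdots e^{\psi_0}$. Note that $g_kD_1=(D_0+\varphi_{k+1})g_k$.

In case (2), if $\varphi_k\in F^n$, then $\psi_k\in F^{n-c}$. So $\psi_k$ raises
weights by at least $n-2c$, both on $\GG$ and on $\ppp$. By \eqref{gauge} we
have $\varphi_{k+1}\in F^{2n-2c}\subset F^{n+1}$. Hence all series converge for
the weight filtration.

In case (1), apply \eqref{E1} $j$ times with $\delta/j$ in place of $\delta$.
Since $j^j\le e^jj!$, we obtain
\[
\frac1{j!}\|(\ad\psi)^jb\|_{(1-\delta)\rho}
\le\bigl(e\Lambda\delta^{-1}\|\psi\|_\rho\bigr)^j\|b\|_\rho.
\]
By \eqref{E2} the same bound holds for $\psi^j(f)$. Put
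$\varepsilon_k=\|\varphi_k\|_{r_k}$, so that
$\|\psi_k\|_{r_k}\le2\Lambda\varepsilon_k$. We estimate $[\varphi_k,\varphi_k]$
and $\chi_k$ at the radius $(1-\delta_k)r_k$, and then the sum in \eqref{gauge}
at the radius $r_{k+1}$. This yields a constant $K$, depending only on
$\Lambda$, such that
\[
\varepsilon_{k+1}\le2^kK\varepsilon_k^2,\qquad
\|e^{\psi_k}f-f\|_{r_{k+1}}\le2^kK\varepsilon_k\|f\|_{r_k},
\]
provided that $2^kK\varepsilon_k\le1$. If $2K\varepsilon_0\le1/2$, then the
numbers $2^{k+1}K\varepsilon_k$ decrease quadratically and have a finite sum.
So $\varphi_k$ tends to zero and $g_kf$ converges, for the norm
$\|\cdot\|_{r/2}$. The remaining assertions follow from the corresponding
properties of the $\psi_k$.
\end{proof}

\section{The Kuranishi family}

\subsection{Statement of the main results}\label{statement}

\begin{theorem}\label{main}
Let $A$ be a smooth and proper dg algebra over $\C$.
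\begin{enumerate}
\item $A$ has a convergent minimal model.
\item Every convergent minimal model of $A$ has a convergent universal element.
\end{enumerate}
\end{theorem}

Let $D=Q+m(x)$ be a convergent universal element for $m$. Then the map $\kappa$
of \S\ref{universal} is holomorphic. Let $S\subset\HH^2(A)$ be the analytic
germ, possibly non-reduced, defined by $\kappa=0$. We call the convergent
deformation $m(t)$ over $S$ a \emph{Kuranishi family}. By Proposition
\ref{formal} its completion is a hull for $\Def_A$.

\begin{theorem}\label{complete}
For every convergent deformation $m_T$ of $m$ over an analytic germ $T$ there
is a morphism $f:T\lra S$ such that $m_T$ is convergently isomorphic to the
pullback of the Kuranishi family along $f$.
\end{theorem}

For $\rho>0$, let $C^\dagger_\rho\subset C$ be the Lie subalgebra of those
$\varphi$ for which $\|\varphi\|_{\rho'}<\infty$ for some $\rho'>\rho$. If
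$\rho$ is small and $t\in S$ is close to $0$, then $[m(t),-]$ is a differential
on $C^\dagger_\rho$. We call the result the \emph{analytic Hochschild complex}
of the fibre at $t$.

\begin{theorem}\label{open}
For every sufficiently small $\rho>0$ there is a neighbourhood of $0$ in $S$
such that, for all $t$ in it, the Taylor expansion of $m(x)$ at $t$ is an
$L_\infty$-quasi-isomorphism
\[
\bigl(V,\ Q(t+x)\bigr)\lra\bigl(C^\dagger_\rho,\ [m(t),-]\bigr).
\]
In particular the analytic Hochschild cohomology of the fibre at $t$ has
dimension at most $\dim\HH^*(A)$, and the Kuranishi family is formally versal
at $t$ for the deformation functor of this complex.
\end{theorem}

\subsection{The choice of weights}\label{choice}
Let $D$ be a universal element, convergent or not. Choose $h$ as in Proposition
\ref{homotopy}, and suppose that it lowers weights on $\CC$ by at most $N_1$.
We now put $w=N_1+2$, and we let $c$ be as in Lemma \ref{bounds}.

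\begin{lemma}\label{regular}
Let $M>7c$ and let $D_0\in\GG^1$ be congruent to $D$ modulo $F^{M-2c}$.
\begin{enumerate}
\item $1-U(D_0)$ raises weights.
\item If $D_0$ is convergent, then $\|1-U(D_0)\|_\rho$ tends to $0$ with $\rho$.
\item If $D_0$ is convergent and congruent to $D$ modulo $F^M$, then it
satisfies the hypotheses of Proposition \ref{existence} for small $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $d$ to $\GG$ by $\ooo$-linearity. Every term of $\ad D-d$ increases the
degree in $x$ by at least one and decreases the length in $y$ by at most one.
So it increases weights by at least $w-1>N_1$. Hence $U(D)-[d,h]$ raises
weights, and so does $1-U(D)$. If $a\in F^n$, then $[\ad a,h]$ maps $F^j$ into
$F^{j+n-2c}$. This proves (1).

For (2), write $D_0=D_0'+D_0''$, where $D_0'$ is the part of weight less than
$M$. By Lemma \ref{bounds}(3) the operator $1-U(D_0')$ is bounded for
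$\|\cdot\|$, and by (1) it raises weights. So its norm at the radius $\rho$ is
$O(\rho)$. By \eqref{E3}, applied with $r=2\rho$, we have
\[
\|[\ad D_0'',h]\|_\rho\le2c\rho^{-2c}\|D_0''\|_{2\rho}=O(\rho^{M-2c}).
\]

In case (3), $\Omega(D_0)$ is convergent and lies in $F^{M-c}$. Hence
$\Lambda^3\|\Omega(D_0)\|_r=O(r^{M-7c})$.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m$ be any minimal model and let $D$ be a universal element for it. Fix
$M>7c$ and let $D_0$ be the part of $D$ of weight less than $M$. By Lemma
\ref{regular} and Proposition \ref{existence} there is a convergent
$D'=Q'+m'(x)$ with $\Omega(D')=0$ and $D'\equiv D$ modulo $F^{M-2c}$. Since
$M-2c>2w$, we have $Q'(x_a)\in\MM^2$, and $m'=m'(0)$ has no terms of arity $0$
or $1$.

By Proposition \ref{conjugacy}(2), $D'$ is conjugate to $D$ by an automorphism
$g$ of $\ppp$ which preserves $\ooo$, and hence $\MM\ppp$. On
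$\ppp/\MM\ppp=\C\yy$ it induces a change of variables
$y_j\mapsto y_j+(\text{longer words})$ relating $m$ and $m'$. So $m'$ is a
convergent minimal model of $A$. This proves (1).

Now suppose that $m$ is already convergent. This time we let $D_0$ be the sum
of $m$ and the part of $D-m$ of weight less than $M$. Then
$\Omega(D_0)\in\MM\GG$. The subspace $\MM\GG$ is a Lie subalgebra which is
stable under $h$ and $\ad D_0$. So by Proposition \ref{existence}(1) the
resulting $D'$ satisfies $m'(0)=m$. Let $d'$ be the differential which $D'$
induces on $\CC$. By Lemma \ref{regular}(1) the null-homotopic chain map
$[d',h]$ is invertible. Hence $(\CC,d')$ is acyclic and $D'$ is universal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Apply \S\ref{choice} to the convergent element $D$. For $\lambda>0$, consider
the Banach algebra of series $\sum c_\alpha s^\alpha$ with
$\sum|c_\alpha|\lambda^{|\alpha|}<\infty$. Its intersection with $I$ is closed,
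by Krull's intersection theorem. Let $R$ be the quotient, and let
$\NN\subset R$ be the ideal of elements vanishing at $s=0$.

Put $\varphi=m_T-m$. By Lemma \ref{regular}(2) we may fix $r\le1/2$ so small
that $\|D\|_{2r}<\infty$, that $\|1-U(D)\|_\rho\le1/8$ for all $\rho\le r$, and
that $\|\varphi\|_{2r}<\infty$ for small $\lambda$. Since $\varphi$ vanishes at
$s=0$, we have $\|\varphi\|_{2r}=O(\lambda)$. All estimates below are for this
fixed $r$ and for $\lambda$ tending to $0$.

By \eqref{E3} the element $D+\varphi$ is $r$-regular. Moreover
\[
\Omega(D+\varphi)=[m(x),\varphi]+\tfrac12[\varphi,\varphi]
\]
has norm $O(\lambda)$ at the radius $r$. It vanishes at $s=0$. It also vanishes
at $x=0$, because $[m_T,m_T]=0$ over $R$. We apply Proposition \ref{existence},
taking for $\AAA$ the elements with coefficients in $\NN$ which vanish at
$x=0$. We obtain $D_T\in\GG^1_R$ with
\[
\Omega(D_T)=0,\qquad D_T|_{x=0}=m_T,\qquad D_T|_{s=0}=D,\qquad
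\|D_T-D\|_{r/2}=O(\lambda).
\]
By \eqref{E3}, $D_T$ is $(r/4)$-regular for small $\lambda$. So Proposition
\ref{conjugacy}(1) yields a homomorphism $g$, congruent to $1$ modulo $\NN$,
with $gD=D_Tg$ on the variables.

Let $\bar g$ be $g$ followed by evaluation at $x=0$. Then $\bar gD=m_T\bar g$ on
the variables. The elements $f_a=\bar g(x_a)$ lie in $\NN$, and they vanish
unless $x_a$ has degree zero. Evaluating on $x_a$ gives $Q(x_a)(f)=0$. So the
$f_a$ define a morphism $f:T\lra S$. Evaluating on $y_j$ shows that
$y_j\mapsto\bar g(y_j)$ intertwines $m(f)$ and $m_T$. This change of variables
has finite norm over $R$, so it is represented by convergent series in $s$ and
$y$. It is the identity at $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Put $r=2\rho$. For small $\rho$ we have $r\le1/4$ and $\|D\|_{4r}<\infty$, and
by Lemma \ref{regular}(2) the element $D$ is $r$-regular. Let $t\in S$. Since
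$Q$ vanishes at $t$, the translate $D(t+x)$ induces a differential $d_t$ on
$\CC$, given by
\[
d_t\varphi=[m(t),\varphi]\quad(\varphi\in C),\qquad
d_t(\partial/\partial x_a)=\pm\frac{\partial D}{\partial x_a}(t).
\]
It preserves $\CC^\dagger=(\bigoplus_a\C\,\partial/\partial x_a)\oplus
C^\dagger_\rho$, and so does $h$. Up to signs and a shift, $(\CC^\dagger,d_t)$
is the cone of the linear part of the $L_\infty$-morphism in the statement. So
we have to show that it is acyclic.

The operator $[d_0,h]$ is induced by $U(D)$. Hence
$\|1-[d_0,h]\|_{\rho'}\le1/4$ for $\rho'\in[r/2,r]$. The difference $d_t-d_0$
is the sum of $\ad(m(t)-m)$ and an operator which vanishes on $C$. The norm of
the latter tends to $0$ with $t$, uniformly for $\rho'\in[r/2,r]$, and so does
$\|m(t)-m\|_{2r}$. By \eqref{E3}, for $t$ close to $0$ we get
\[
\|1-[d_t,h]\|_{\rho'}\le1/2\qquad\text{for all }\rho'\in[r/2,r].
\]
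So the null-homotopic chain map $[d_t,h]$ is invertible on $\CC^\dagger$, which
is therefore acyclic. The last assertion follows since
$L_\infty$-quasi-isomorphisms induce isomorphisms of deformation functors, and
Maurer-Cartan elements map smoothly to their gauge classes \cite{Ma}.
\end{proof}

\begin{remark}
In the proof of Theorem \ref{main}(1) the element $D_0$ is a polynomial, and
each coefficient of $D'$ is reached after finitely many ring operations. So all
coefficients of $D'$ lie in the subring of $\C$ generated by $1/2$ and the
finitely many coefficients of $h$ and $D_0$. Thus To\"en's theorem \cite{Toe}
has a counterpart for the versal deformation of $A$.
\end{remark}

\section{Deformations of abelian categories}\label{abelian}

In this section we return to the setting of \cite{LV1}. Let $\aaa$ be an
essentially small $\C$-linear abelian category. We assume that the standard dg
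enhancement of $D^b(\aaa)$ is Morita equivalent to a smooth and proper dg
algebra $A$. For an Artin local $\C$-algebra $R$, let $\Def_\aaa(R)$ be the set
of equivalence classes of flat $R$-deformations of $\aaa$.

\begin{theorem}\label{hull}
The functor $\Def_\aaa$ has a hull which is the completed local ring of an
analytic germ $S\subset\HH^2(A)$, defined by $\dim\HH^3(A)$ holomorphic
equations. The versal formal deformation of $\aaa$ corresponds to the
completion of a convergent family of curved $A_\infty$-algebras over $S$.
\end{theorem}

\begin{proof}
Let $\mathfrak{i}$ be the linear category of injective objects of
$\operatorname{Ind}(\aaa)$. By \cite[Theorems 8.8, 8.17 and B.4]{LV1}, the flat
deformations of $\aaa$ up to equivalence correspond to the strict flat linear
deformations of $\mathfrak{i}$ up to isomorphism. The latter are the gauge
classes of Maurer-Cartan elements in the shifted Hochschild complex of
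$\mathfrak{i}$. By \cite[\S6]{LV2} this dg Lie algebra is quasi-isomorphic to
the shifted Hochschild complex of the enhancement of $D^b(\aaa)$. By Morita
invariance \cite{Ke} it is quasi-isomorphic to that of $A$. Hence
$\Def_\aaa\cong\Def_A$, and the result follows from Theorem \ref{main} and
Proposition \ref{formal}.
\end{proof}

\begin{corollary}\label{arcs}
Consider a compatible system of flat deformations of $\aaa$ over the rings
$\C[\hbar]/(\hbar^i)$, and let $n\geq1$. There is a convergent family of curved
$A_\infty$-algebras over a disc whose reduction modulo $\hbar^n$ corresponds to
the given deformation over $\C[\hbar]/(\hbar^n)$.
\end{corollary}

\begin{proof}
By Theorem \ref{hull} the system is induced by a formal arc $t(\hbar)$ with
$t(0)=0$ and $\kappa(t(\hbar))=0$. By Artin's theorem \cite{Ar}, a formal
solution of a system of analytic equations can be approximated to any order by
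convergent solutions. Pull back the Kuranishi family along such a solution.
\end{proof}

In particular this applies to the formal quantization of
$\operatorname{coh}(X)$ attached in \cite{Ko1} to a Poisson structure on a
smooth projective variety $X$. No vanishing of $H^2(X,\ooo_X)$ is needed, and no
line bundle has to lift.

\begin{remark}\label{fibres}
Each fibre of a Kuranishi family determines an uncurved $A_\infty$-category
with finite dimensional morphism complexes. Its objects are the pairs
$(L,\delta)$, where $L$ is a finite dimensional graded space and
$\delta\in\End(L)\otimes W$ is an element of degree zero whose components have
small operator norm and which satisfies
\[
\sum_{n\ge0}m_n(t)(\delta,\dots,\delta)=0.
\]
For $t=0$ this includes all twisted complexes over $A$ up to isomorphism, since
a strictly triangular $\delta$ is conjugate to an arbitrarily small one. The
equation is analytic in $(t,\delta)$. So by \cite{Ar} a twisted complex which
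deforms formally along an analytic arc in $S$ also deforms analytically along
it. For general $t$ there may be few objects, just as a general complex torus
carries few coherent sheaves.
\end{remark}

\end{document}
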